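\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,bm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathrm E}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\DET}{\mathrm{OPT}_{\mathrm{det}}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}

\title{An efficient approximation scheme for stochastic parallel machine scheduling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The total weighted completion time on identical parallel machines has long been known to admit a polynomial-time approximation scheme. When processing times are independent random variables, the best known performance ratios grow with the bound~$\Delta$ on their squared coefficients of variation. They stay away from one even for exponential distributions, where the best ratio is~$4/3$. We present an efficient polynomial-time approximation scheme for every fixed~$\Delta$. It allows arbitrary weights, release dates, and any number of machines, and it competes with an optimal adaptive policy. The scheme follows from a result that needs no assumption on the distributions beyond finite means: In time $f(\eps)$ times a polynomial in the input size, one can compute a policy whose expected cost exceeds the optimum by at most~$\eps$ times the optimal cost of the deterministic instance with the same means. Randomization is used only at the outset, to distribute the jobs over machine pools of constant size.
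\end{abstract}

\section{Introduction}

We consider a set~$J$ of $n$ jobs that must be processed without interruption on $m$ identical parallel machines. Job~$j$ has a weight $w_j>0$, a release date $r_j\ge0$, and a processing time, and the objective is the weighted sum of the completion times. For known processing times this is the strongly NP-hard problem $P|r_j|\sum w_jC_j$. Its approximability is well understood. Skutella and Woeginger~\cite{SW00} gave a polynomial-time approximation scheme (PTAS) for the case without release dates, and Afrati et al.~\cite{ABC99} gave one for the general case.

\paragraph{Stochastic Scheduling.}
In the problem $P|r_j,\bm p_j\sim\mathrm{stoch}|\E[\sum w_j\bm C_j]$, the processing times are independent nonnegative random variables~$\bm p_j$ with known distributions and means $\mu_j\in(0,\infty)$. The value of~$\bm p_j$ is observed when $j$ completes. A solution is a \emph{non-anticipative policy} in the sense of Möhring, Radermacher, and Weiss~\cite{MRW84}. At any time, it may start a released job on an idle machine or decide to wait, using the distributions, its past observations, and private coin tosses. Decisions made at the same instant are made one after another, which matters only if processing times can be zero.

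The processing times of jobs not yet started are independent of everything that has happened so far. In particular, the starting time~$\bm S_j$ of job~$j$ is independent of~$\bm p_j$. We write $\OPT$ for the infimum of $\E[\sum_jw_j\bm C_j]$ over all policies, and $\Delta$ for an upper bound on $\Var[\bm p_j]/\mu_j^2$ for all jobs~$j$.

\paragraph{Weighted Shortest Expected Processing Time Rule.}
Without release dates, the best known performance ratios in terms of~$\Delta$ are those of the WSEPT rule, which starts the jobs greedily in order of non-increasing~$w_j/\mu_j$. The rule is optimal on one machine~\cite{Rot66}. For parallel machines, Möhring, Schulz, and Uetz~\cite{MSU99} proved the ratio $1+\frac12(1+\Delta)$. Jäger and Skutella~\cite{JS18} lowered it to
\[1+\frac12\cdot\frac{1+\Delta}{1+\min\{2,\sqrt{2+2\Delta}\}},\]
which equals $4/3$ for exponential distributions. Recently, von Aspern, Schulz, and Vairo~\cite{ASV26} obtained $1+(1+\Delta)/(3+\sqrt{7+2\Delta})$ for $\Delta\ge1$.

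No analysis of WSEPT can go much further. Its ratio is $\frac12(1+\sqrt2)$ for deterministic jobs~\cite{KK86}, at least $1.243$ for exponential jobs~\cite{JSU13}, and $\Omega(\sqrt\Delta)$ in general~\cite{CFMM14}. Other simple classes of policies face similar barriers. Policies that assign the jobs to machines in advance lose a factor $\Omega(\Delta)$~\cite{SSU16}, and index policies lose $\Omega(\Delta^{1/4})$~\cite{EFMM19}. Policies with a fixed job order lose $\Omega(\log n)$ already on two machines~\cite{Hwa26}.

\paragraph{Further Approximation Results from the Literature.}
In the presence of release dates, Schulz~\cite{Sch08} achieves performance ratio $2+\Delta$. For unit weights, Im, Moseley, and Pruhs~\cite{IMP15} give an $O(\log^2n+m\log n)$-approximation, as well as a constant ratio with $(1+\eps)m$ machines if $m$ is at least logarithmic in~$n$.

The approximation schemes that we are aware of all concern unit weights, no release dates, and Bernoulli jobs, whose processing time is either zero or one given value. Following work by Gupta, Moseley, and Zhou~\cite{GMZ23}, Antoniadis, Hoeksma, Schewior, and Uetz~\cite{AHSU25} found a PTAS for a constant number of such values. Hwang~\cite{Hwa26} found a quasi-polynomial scheme for arbitrarily many. Both exploit that the outcome of a Bernoulli job is known as soon as it starts. Computing $\OPT$ exactly is \#P-hard even for two-point distributions and unit weights~\cite{MPUZ26}.

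\paragraph{Our Contribution and Outline.}
The \emph{mean-value instance} is the deterministic instance in which job~$j$ has processing time~$\mu_j$. Let $\DET$ be its optimal objective value. We assume that $\mu_j$, $\Pr[\bm p_j\le t]$, and $\E[\bm p_j\mathbf 1\{\bm p_j\le t\}]$ can be computed in polynomial time for rational~$t$. Approximate values suffice; see the remark in Section~\ref{sec:main}. Throughout, $m\ge2$, and $|I|$ denotes the input size.

\begin{theorem}\label{thm:main}
There is a computable function~$f$ with the following property. Given $\eps>0$ and an instance~$I$ of $P|r_j,\bm p_j\sim\mathrm{stoch}|\E[\sum w_j\bm C_j]$ with arbitrary distributions, a randomized algorithm computes in time $f(\eps)\cdot\poly(|I|)$ a policy whose expected total weighted completion time is at most
\[\OPT+\eps\cdot\DET.\]
Every decision of the policy can be computed within the same time bound.
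\end{theorem}

The expectation includes the coin tosses of the algorithm. The ratio $\DET/\OPT$ is bounded in all the following cases, so that the additive guarantee becomes a multiplicative one.

\begin{corollary}\label{cor:ptas}
The problem $P|r_j,\bm p_j\sim\mathrm{stoch}|\E[\sum w_j\bm C_j]$ has a randomized $(1+\eps)$-approximation algorithm with running time $f(\eps/c)\cdot\poly(|I|)$, where
\begin{enumerate}[(i)]
\item $c=2\Delta+12$, or
\item $c=4M+10$ if $\E[\min\{\bm p_j,M\mu_j\}]\ge\mu_j/2$ for all jobs~$j$, or
\item $c=2+2n/m$ for arbitrary distributions.
\end{enumerate}
\end{corollary}

We highlight some consequences.
\begin{itemize}
\item For every fixed~$\Delta$, the performance ratios of~\cite{MSU99,JS18,ASV26,Sch08} for identical machines are replaced by $1+\eps$. The exponent of the running time depends neither on~$\eps$ nor on~$\Delta$ or~$m$. A fully polynomial scheme is not to be expected, since the case $\Delta=0$ is strongly NP-hard.
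\item For exponential distributions the ratio drops from $4/3$ to $1+\eps$, and with release dates from~$3$ to $1+\eps$. To our knowledge, no approximation scheme for weighted exponential jobs was known even on two machines.
\item Part~(ii) covers heavy tails with infinite variance, for example Pareto distributions whose shape parameters are bounded away from~$1$.
\item A fixed assignment to single machines can lose a factor $\Omega(\Delta)$. In contrast, a random fixed assignment to pools of about $k$ machines loses only $1+O((1+\Delta)\sqrt{(\log k)/k})$, however large $m$ is (Theorem~\ref{thm:pools} and Lemma~\ref{lem:det}).
\end{itemize}
The function~$f$ is elementary but enormous, so the result is of theoretical interest only. We do not obtain a constant performance ratio in polynomial time when $\Delta$ and $n/m$ are both unbounded.

In Section~\ref{sec:det} we compare $\DET$ with $\OPT$. Section~\ref{sec:pools} reduces the number of machines to a constant. The proof there samples starting times independently, as in the rounding procedures of~\cite{IMP15,SSU16}, but it uses no additional machines. Section~\ref{sec:core} is the heart of the paper and solves instances that live on a single time scale. It merges the jobs into a constant number of items and shows that an arbitrary adaptive policy can be simulated with these items. Merging small jobs according to rounded signatures goes back to work on stochastic knapsack and related problems~\cite{BGK11,LY13,FLX18}. There, one outcome is observed after the other. Here, the machines work in parallel and reveal their outcomes with delay, and we deal with this by running the simulation speculatively and rolling it back. Finally, Section~\ref{sec:main} combines the time scales by a shifting argument in the spirit of~\cite{SW00,ABC99}. All constants hidden in $O(\cdot)$ are absolute.

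\section{Comparison with the mean-value instance}\label{sec:det}

The following lemma shows that Theorem~\ref{thm:main} implies Corollary~\ref{cor:ptas}.

\begin{lem}\label{lem:det}
In each of the three cases of Corollary~\ref{cor:ptas} we have $\DET\le c\cdot\OPT$.
\end{lem}

\begin{proof}
Suppose that the jobs of the mean-value instance are started in a fixed order, each as early as possible. Then job~$j$ starts no later than the largest release date among $j$ and its predecessors, plus $1/m$ times the total processing time of its predecessors.

For~(ii), consider any policy, let $e_j\coloneqq\E[\bm C_j]\ge r_j+\mu_j$, and fix $t>0$. A job with $e_j\le t$ starts by time~$2t$ with probability at least~$\frac12$. In that case it is processed for at least $\min\{\bm p_j,M\mu_j\}$ time units before time $(M+2)t$. As $\bm S_j$ and $\bm p_j$ are independent, we get $\frac14\sum_{j:e_j\le t}\mu_j\le(M+2)mt$. Hence, in the order of non-decreasing~$e_j$, job~$j$ completes by time $e_j+(4M+8)e_j+\mu_j\le(4M+10)e_j$.

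Case~(i) is the special case $M=(1+\Delta)/2$, because $\E[(\bm p_j-M\mu_j)^+]\le\E[\bm p_j^2]/(4M\mu_j)\le\mu_j/2$.

For~(iii), number the jobs in WSEPT order, and let $\ell_j\coloneqq\frac1m\sum_{i\le j}\mu_i$ and $e_j\coloneqq\max\{r_j,\ell_j\}$. In the order of non-decreasing~$e_j$, job~$j$ completes by time $2e_j+\mu_j\le2(r_j+\mu_j)+2\ell_j$. For $i\le j$ we have $w_j\mu_i\le\sqrt{w_j\mu_i\cdot w_i\mu_j}\le\frac12(w_i\mu_i+w_j\mu_j)$. Thus $\sum_jw_j\ell_j\le\frac nm\sum_jw_j\mu_j$, and the claim follows from $\sum_jw_j(r_j+\mu_j)\le\OPT$.
\end{proof}

The \emph{waiting cost} $\sum_jw_j\E[\bm S_j]$ of a policy differs from its objective value by the constant $\sum_jw_j\mu_j$. Since we aim for an additive guarantee, we use the waiting cost from now on. Its infimum for a job set~$J'$ is denoted by $\opt(J')$, and $\opt\coloneqq\opt(J)$.

We call numbers $\tau_j$, $j\in J$, \emph{estimates of rate~$\rho$} if
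\begin{equation}\label{eq:estimates}
\tau_j\ge r_j+\mu_j\quad\text{for all }j\qquad\text{and}\qquad\sum_{j:\tau_j\le t}\mu_j\le\rho t\quad\text{for all }t\ge0.
\end{equation}
Their \emph{value} is $D\coloneqq\sum_jw_j\tau_j$. The completion times in any feasible schedule for the mean-value instance are estimates of rate~$m$.

\begin{lem}\label{lem:basic}
If there are estimates of rate at most~$m$ and value~$D$, then $\opt\le2D$. Moreover, $\sum_g\opt(J_g)\le\opt$ for every partition of~$J$ into sets~$J_g$, where each set is scheduled on all $m$ machines.
\end{lem}

\begin{proof}
Assign every job to a uniformly random machine. Let each machine process its jobs in order of the estimates, starting no job~$j$ before~$\tau_j$. Then $\E[\bm S_j]\le2\tau_j$ by~\eqref{eq:estimates}. For the second claim, a policy for~$J_g$ can imitate any policy for~$J$ by drawing the processing times of the absent jobs itself.
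\end{proof}

\section{Reduction to a constant number of machines}\label{sec:pools}

In this section we show that adaptivity is only needed within small groups of machines.

\begin{theorem}\label{thm:pools}
Let $k\ge400$, and let the machines be partitioned into pools of at least~$k$ and at most~$2k$ machines. Assign every job independently to the pool of a uniformly random machine. If there are estimates of rate~$m$ and value~$D$, then the expected sum of the optimal waiting costs of the pools is at most
\[\opt+O\bigl(\sqrt{(\log k)/k}\bigr)\cdot D.\]
\end{theorem}

The idea is to give every job a target starting time that is distributed as under a near-optimal policy. Postponing a small fraction of the jobs creates enough slack for almost every job to find an idle machine at its target time. The few remaining jobs go to one reserve machine per pool. The target times occur only in the proof, so the algorithm need not know them.

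\begin{proof}
Fix a policy with starting times~$\bm S_j^*$ and waiting cost at most $\opt+D/k$, and let $\eta\coloneqq8\sqrt{(\ln k)/k}\le1$. For every job~$j$ draw a \emph{target time}~$z_j$, independently of everything else. With probability $1-\eta$ it is drawn from the distribution of~$\bm S_j^*$, and with probability~$\eta$ it is a uniformly random point $u_j\in[8\tau_j,16\tau_j]$. Then $z_j\ge r_j$ and
\begin{equation}\label{eq:target}
\sum_jw_j\E[z_j]\le\opt+D/k+12\eta D=O(D).
\end{equation}

Fix a time~$t$. The probability that $u_j\le t<u_j+\bm p_j$ is zero unless $\tau_j\le t/8$. It is at most $\mu_j/(8\tau_j)\le4\mu_j/t$ if $t\le32\tau_j$, and at most $\Pr[\bm p_j>t/2]\le2\mu_j/t$ otherwise. By~\eqref{eq:estimates} these probabilities sum to at most~$m/2$. Furthermore, $\bm S_j^*$ is independent of~$\bm p_j$, and the fixed policy never runs more than $m$ jobs at once. Therefore,
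\[\sum_j\Pr[z_j\le t<z_j+\bm p_j]\le(1-\eta)m+\eta m/2=(1-\eta/2)m.\]
Consider a pool with $k'$ machines, and let $N(t)$ be the number of its jobs with $z_j\le t<z_j+\bm p_j$. This is a sum of independent indicator variables with mean at most $(1-\eta/2)k'$. Since $\eta k'\ge4$, the Chernoff bound gives
\begin{equation}\label{eq:chernoff}
\Pr[N(t)\ge k'-1]\le\exp(-\eta^2k'/32)\le k^{-2}.
\end{equation}
The same bound holds if some jobs are left out of the count.

The pool uses the following policy, in which one machine is set aside as a reserve. Job~$j$ starts at time~$z_j$ if one of the other $k'-1$ machines is idle, and it is \emph{rejected} otherwise. The reserve machine processes the rejected jobs in order of $y_j\coloneqq\max\{z_j,\tau_j\}$, each as early as possible but not before~$y_j$. A rejected job~$j$ thus starts no later than $z_j+\tau_j$ plus the total processing time of the other rejected jobs~$i$ of its pool with $\tau_i\le y_j$.

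Condition on $z_j$ and on the pool of~$j$. By~\eqref{eq:chernoff}, job~$j$ is rejected with probability at most~$k^{-2}$. For $i\ne j$, the event that $i$ belongs to this pool and both $i$ and~$j$ are rejected is independent of~$\bm p_i$. It implies that the jobs other than $i$ and~$j$ contribute at least $k'-1$ to~$N(z_j)$, so its probability is at most $(k'/m)k^{-2}$. Using~\eqref{eq:estimates}, the conditional expected starting time of~$j$ is at most
\[z_j+\frac{\tau_j}{k^2}+\frac{k'}{mk^2}\sum_{i:\tau_i\le y_j}\mu_i\;\le\;z_j+\frac{\tau_j}{k^2}+\frac2k(z_j+\tau_j).\]
Taking the weighted sum and applying~\eqref{eq:target} proves the theorem.
\end{proof}

\section{An additive approximation scheme for a single time scale}\label{sec:core}

We call an instance \emph{normalized} if $\sum_j\mu_j\le1$, $\sum_jw_j\le1$, and $r_j\le1$ for all~$j$. Note that then $\opt\le2$.

\begin{theorem}\label{thm:core}
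For a normalized instance and $\eps>0$, a deterministic policy with waiting cost at most $\opt+O(\eps)$ can be computed in time $f_1(m,\eps)\cdot\poly(|I|)$, where $f_1$ is a computable function.
\end{theorem}

We merge the jobs into a bounded number of items and schedule these optimally by dynamic programming. The difficulty is to show that merging costs little. A small job takes a little time in most realizations, but with a small probability it blocks its machine for long, and neither effect can be ignored. We first choose a threshold that separates the two effects.

\paragraph{Parameters and signatures.}
We may assume that $1/\eps\ge4$ is an integer. Let $H\coloneqq\eps^{-2}$, $\theta_0\coloneqq\eps^3/m$, and $\theta_{i+1}\coloneqq\theta_i^{17}$. The intervals $(\theta_i^{16},\theta_i/\eps]$ are pairwise disjoint. Hence we can find $i<1/\eps$ such that $\theta\coloneqq\theta_i$ satisfies
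\begin{equation}\label{eq:gap}
\sum_j\E\bigl[\bm p_j\mathbf 1\{\theta^{16}<\bm p_j\le\theta/\eps\}\bigr]\le\eps.
\end{equation}
Let $\lambda\coloneqq\theta^4$, and observe that $\theta\le\eps$ and $mH\le1/\theta$.

A processing time is \emph{tiny} if it is at most $\lambda^4=\theta^{16}$, \emph{medium} if it lies in $(\lambda^4,\theta]$, and \emph{long} if it exceeds~$\theta$. Tiny and medium processing times are called \emph{short}. We use the same words for a job in a given realization. Applying Markov's inequality separately to the processing times below and above~$\theta/\eps$, we get from~\eqref{eq:gap} that
\begin{equation}\label{eq:long}
\sum_j\Pr[\bm p_j>\theta]\le2\eps/\theta.
\end{equation}
The \emph{category} of a long processing time~$p$ is $\theta\lceil p/\theta\rceil$ if $p\le H$, and $\infty$ otherwise.

The \emph{signature}~$a_j$ of job~$j$ is the vector with the following $d\coloneqq3+H/\theta$ entries:
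\begin{itemize}
\item the weight~$w_j$,
\item the partial means $v_j\coloneqq\E[\bm p_j\mathbf 1\{\bm p_j\text{ tiny}\}]$ and $\E[\bm p_j\mathbf 1\{\bm p_j\text{ medium}\}]$,
\item for every category~$s$, the probability~$q_j(s)$ that $\bm p_j$ is long with category~$s$.
\end{itemize}
The \emph{size} of~$j$ is $|a_j|$, where $|\cdot|$ is the $\ell_1$-norm. For a collection~$X$ of jobs, $a(X)$, $w(X)$, $v(X)$, and $q_X(s)$ denote the corresponding sums. By~\eqref{eq:long}, the total size is $|a(J)|\le2/\theta$. Finally, let
\[K\coloneqq(1+1/\theta)(1+d/\lambda)^d,\qquad\beta\coloneqq\lambda^4/K,\qquad\gamma\coloneqq\beta^2.\]

\paragraph{Classes and items.}
Every job of size greater than~$\beta$ forms a \emph{class} and an \emph{item} of its own. Two of the other jobs belong to the same class if their release dates round up to the same multiple of~$\theta$ and the entries of their vectors $a_j/|a_j|$ round down to the same multiples of~$\lambda/d$. There are at most $K$ classes of this second kind. We cut each of them greedily into \emph{blocks} whose size lies in $[\beta,2\beta]$, except that the last block may be smaller. The blocks are items as well. The number~$b$ of items is at most $2/(\theta\beta)+K$, and
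\begin{equation}\label{eq:class}
\Bigl|\frac{a_i}{|a_i|}-\frac{a_j}{|a_j|}\Bigr|\le\lambda\qquad\text{for any two jobs $i,j$ of the same class.}
\end{equation}

The items form a new scheduling instance. Let $\bar{\bm p}_j$ be the category of~$\bm p_j$ if $\bm p_j$ is long, and $\bm p_j$ rounded up to a multiple of~$\gamma/n$ if it is short. Item~$B$ has weight~$w(B)$ and the rounded release date of its jobs. Its processing time~$\bm P_B$ is the least multiple of~$\gamma$ that exceeds $\sum_{j\in B}\bar{\bm p}_j$, or $\infty$ if this sum is infinite. The \emph{truncated cost} of a policy for the items is $\sum_Bw(B)\E[\min\{\bm S_B,H\}]$. Such a policy is allowed to leave items unstarted.

\begin{lem}\label{lem:dp}
A deterministic policy for the items with minimum truncated cost can be computed in time $f_1(m,\eps)\cdot\poly(|I|)$.
\end{lem}

\begin{proof}
All release dates and finite processing times of items are multiples of~$\gamma$, and the processing times are positive. Rounding all starting times of a policy down to multiples of~$\gamma$ therefore keeps the schedules feasible. It also preserves non-anticipativity. Indeed, for a multiple~$t$ of~$\gamma$, an item completes before $t+\gamma$ in the original schedule if and only if it completes by time~$t$ in the rounded one.

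So it suffices to make decisions at the $H/\gamma$ multiples of~$\gamma$ in $[0,H)$. A state consists of the time, the set of unstarted items, and the running items with their starting times. The number of states is bounded in terms of $m$ and~$\eps$, and backward induction yields an optimal policy. The required probabilities $\Pr[\bm P_B=t]$ for $t\le H$ are obtained by convolution over a grid of $O(nH/\gamma)$ points.
\end{proof}

\begin{lem}\label{lem:sim}
Some policy for the items has truncated cost at most $\opt+O(\eps)$.
\end{lem}

The policy maintains a \emph{virtual run} of a near-optimal policy for the jobs. In every round it speculates that the next few jobs are short, and it processes items with about the same total signature in their place. If one of these items turns out to be long, the virtual run is rolled back and a suitable virtual job is declared long. Short processing times are not coupled at all, because only their sums matter.

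\begin{proof}
Let $\Pi$ be a deterministic policy for the jobs with waiting cost at most $\opt+\eps$. For every class, arrange its items in some order and repeat this order forever. The first occurrence of an item in this sequence is the item itself. All later occurrences are independent \emph{copies}. A copy is never processed; the policy draws its outcome itself.

The policy idles until time~$2\theta$. It then performs rounds until the virtual time, which starts at~$0$, has reached~$H$. A round that begins at virtual time~$t$ has four steps.
\begin{enumerate}
\item Continue the virtual run tentatively. For every job that $\Pi$ starts, draw a fresh processing time from its distribution conditioned on being short. Let $X$ be the set of these jobs. Stop on reaching virtual time $\min\{t+\theta,H\}$, or just before $\Pi$ starts a job that would raise $|a(X)|$ above~$\lambda$. If the latter happens for the very first job of the round, start it nevertheless, stop immediately afterwards, and call the round \emph{special}. Let $t'$ be the virtual time at which we stop.
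\item For every class~$\cK$ with $X_\cK\coloneqq X\cap\cK\ne\emptyset$, select the next entries of its sequence until their total size is at least $|a(X_\cK)|$. Let $Y_\cK$ be the collection of these entries, and let $Y$ be the union of all~$Y_\cK$.
\item List schedule the items in~$Y$, but not the copies, on the idle machines, and wait until they have completed. However, as soon as one of them is still running $2\theta$ time units after its start, \emph{abandon} the unstarted items in~$Y$ for good and wait for exactly $2\theta$ further time units.
\item If no entry of~$Y$ has been found to take longer than~$2\theta$, the tentative run becomes definitive. Otherwise the round is called \emph{long}. Let $B\in Y_\cK$ be the entry in question, and choose $j\in X_\cK$ with probability $\pi_j\coloneqq|a_j|/|a(X_\cK)|$. Reset the virtual run to the moment just after the start of~$j$, and declare~$j$ long with category $\theta\lfloor\bm P_B/\theta\rfloor$. As soon as $\bm P_B$ is known, draw the virtual processing time of~$j$ conditioned on this category. In either case, if the round has taken less real time than the virtual time has advanced, idle for the difference.
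\end{enumerate}
If these instructions ever cannot be carried out, the policy stops.

A round is \emph{regular} if at most one job in the entries of~$Y$ is long and if, in every selected block, the numbers $\min\{\bar{\bm p}_j,\theta\}$ other than the largest one sum to at most~$\theta/2$. In a regular round, an entry without a long job has $\bm P_B<2\theta$. An entry containing a long job of finite category~$s\ge2\theta$ has $s<\bm P_B<s+\theta$. So Steps~3 and~4 detect the long entry and use its correct category. We follow the process only up to the first irregular round.

\medskip\noindent\emph{The rounds can be carried out.}
The \emph{lag}, that is, real time minus virtual time at the end of a round, is initially~$2\theta$ and never decreases. The jobs in~$X$ are released by time $t+\theta$, so the items in~$Y$ are released by time $t+2\theta$, as required.

Next, suppose that a virtual job~$j$ with virtual starting time~$S_j$ was declared long with finite category~$s$ because of an item~$B$. That round ended $4\theta$ or more time units after the start of~$B$. If $j$ completes by virtual time $t+\theta$, then $t-S_j>s-2\theta$. When a later round begins at virtual time~$t$, more than $s+2\theta>\bm P_B$ time units have thus elapsed since $B$ was started, so $B$ has completed. Hence Step~1 only needs information that is already available. Conversely, every item still running at the beginning of a round corresponds to a virtual job that occupies its machine throughout the round. If $h$ real machines are idle at that moment, the jobs in~$X$ therefore use at most $h$ virtual machines. In particular, $h\ge1$ unless $X=\emptyset$.

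\medskip\noindent\emph{The number of rounds.}
A long virtual job occupies a machine for more than $\theta$ time units. So there are at most $m(H/\theta+1)\le2/\theta^2$ long rounds. Of the other rounds, at most $H/\theta+1$ end because of the time limit. In each remaining round, either $X$ or $X$ together with the next job has size greater than~$\lambda$. That next job is started definitively in the following round, so every job is counted at most twice. Altogether, the number of rounds is at most $R=O(1/(\theta\lambda))$, and $R\lambda^2=O(\theta^3)$.

\medskip\noindent\emph{The virtual run is almost a true run.}
A true run of~$\Pi$ can be generated in rounds as well. Perform Step~1, and then decide independently for every $j\in X$, with the true probabilities, whether it is long and what its category is. Reset the run to just after the start of the first long job, if there is one, and draw its processing time conditioned on its category. Given the past and the tentative run, both processes thus produce either no long job or a pair $(j,s)$. We compare the two distributions.

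In a special round, $Y$ consists of the single job in~$X$ or a copy of it. The round is regular and the distributions coincide.

Consider any other round. The vector $a(Y_\cK)/|a(Y_\cK)|$ is a convex combination of vectors $a_i/|a_i|$ with $i\in\cK$. The difference $|a(Y_\cK)|-|a(X_\cK)|$ lies in $[0,2\beta]$, and it vanishes for all but $K$ classes. With~\eqref{eq:class} this yields
\begin{equation}\label{eq:match}
\sum_\cK\sum_{j\in X_\cK}\bigl|a_j-\pi_j\,a(Y_\cK)\bigr|\le\lambda|a(X)|+2K\beta\le2\lambda^2.
\end{equation}
In particular, $|a(Y)|\le2\lambda$ and $v(Y)\le v(X)+2\lambda^2$.

Two jobs in~$Y$ are long with probability at most $4\lambda^2$. For a block, the numbers $\tilde p_j\coloneqq\min\{\bar{\bm p}_j,\theta\}$ have total mean at most $2\beta+\gamma\le3\beta$. If they violate the condition for regularity, then $\sum_{i\ne j}\tilde p_i\tilde p_j>\theta^2/4$, which has probability at most $36\beta^2/\theta^2$. A round selects at most $b$ entries, and $b\beta^2/\theta^2=O(\lambda^2)$. So the round is irregular with probability $O(\lambda^2)$.

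In the true run, the pair $(j,s)$ has probability between $(1-\lambda)q_j(s)$ and $q_j(s)$. In the simulation, consider the event that exactly one job in~$Y$ is long, that it lies in~$Y_\cK$ and has category~$s$, and that $j\in X_\cK$ is chosen. Its probability lies between $(1-2\lambda)\pi_jq_{Y_\cK}(s)$ and $\pi_jq_{Y_\cK}(s)$. By~\eqref{eq:match}, the two distributions have total variation distance $O(\lambda^2)$, even if an irregular round counts as a separate outcome.

Consequently, we can couple the two processes round by round so that the following event~$\mathcal G$ has probability $1-O(\theta^3)$: All rounds are regular, and the virtual run agrees with a true run of~$\Pi$ up to time~$H$.

\medskip\noindent\emph{The lag is small.}
Consider a regular round with $X\ne\emptyset$; a round with $X=\emptyset$ does not change the lag. Let $x(X)$ be the sum of the tiny processing times drawn in Step~1. Let $x(B)$ and $x(Y)$ be the sums of the tiny processing times in an entry~$B$ and in all of~$Y$. Let $y$ be the sum of the medium processing times in the items of~$Y$, not counting copies, plus the amounts added by rounding their short jobs and the items themselves.

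The jobs in~$X$ start within $[t,t']$ on at most $h$ machines, so $x(X)\le h(t'-t)+h\lambda^4$. If no item in~$Y$ is long, Step~3 takes at most $x(Y)/h+\max_Bx(B)+2y$ time units. Otherwise it takes at most $x(Y)/h+y+4\theta$. A reset gives up at most $\theta$ units of virtual time. Hence the lag grows by at most
\begin{equation}\label{eq:lag}
\bigl(x(Y)-x(X)\bigr)^++\max_Bx(B)+\lambda^4+2y+5\theta\cdot\mathbf 1\{\text{the round is long}\}.
\end{equation}

We claim that the first two terms have expectation $O(\lambda^2)$, given the past. In a special round both are at most~$\lambda^4$. In any other round, condition on~$Y$. Then $x(Y)$ has mean $v(Y)\le v(X)+2\lambda^2$ and variance at most $\lambda^4v(Y)\le2\lambda^5$. Since $v(B)\le2\lambda^4$ for all items,
\[\E\bigl[\max_Bx(B)^2\bigr]\le\sum_{B\in Y}\bigl(\lambda^4v(B)+v(B)^2\bigr)\le6\lambda^5.\]
In Step~1, each job is added to~$X$ before its processing time is drawn. As it is short with probability at least $1-\lambda\ge\frac12$, its contribution to~$x(X)$ has mean at least~$v_j$ and variance at most $2\lambda^4v_j$. The deviations from these means form a martingale with total variance at most~$2\lambda^5$. Therefore $\E[(v(X)-x(X))^+]\le\sqrt{2\lambda^5}$, and the claim follows.

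Every item is selected at most once. By~\eqref{eq:gap}, the sum of~$y$ over all rounds thus has expectation at most $\eps+(b+1)\gamma\le2\eps$. On~$\mathcal G$, the number of long rounds is at most the number of long jobs in the true run, whose expectation is bounded by~\eqref{eq:long}. Summing~\eqref{eq:lag} over the rounds shows that the final lag~$L$ satisfies
\begin{equation}\label{eq:totallag}
\E[L\,\mathbf 1_{\mathcal G}]\le2\theta+O(R\lambda^2)+4\eps+10\eps=O(\eps).
\end{equation}

\medskip\noindent\emph{The truncated cost.}
Assume that $\mathcal G$ occurs. After every round and for every class, the total size of the entries selected so far is at least that of the jobs started in the virtual run. So the items not yet selected have at most the size of the jobs not yet started virtually. By~\eqref{eq:class}, their weight exceeds the weight of these jobs by at most $\lambda|a(\cK)|$ per class, and by at most $2\lambda/\theta$ in total. Items are abandoned only in long rounds that are not special. Their total weight is thus at most $2\lambda\cdot2/\theta^2$. The two amounts add up to $O(\theta^2)$.

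For $t<H$, let $U(t)$ be the weight of the jobs that the virtual run has not started by time~$t$. The first round that ends after virtual time~$t$ ends by real time $t+\theta+L$. At that time the unstarted items have weight at most $U(t)+O(\theta^2)$. Integrating over~$t$ and using $w(J)\le1$ gives
\[\sum_Bw(B)\min\{\bm S_B,H\}\le\theta+L+\int_0^HU(t)\,dt+O(H\theta^2).\]
The integral is at most the weighted sum of starting times in the true run of~$\Pi$. Outside~$\mathcal G$, the left-hand side is at most~$H\le1/\theta$. Together with~\eqref{eq:totallag}, the truncated cost is at most $\opt+O(\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Follow the policy of Lemma~\ref{lem:dp} until time~$H$. To process an item~$B$, run its jobs consecutively on the chosen machine. This takes less than $\bm P_B$ time units and reveals~$\bm P_B$, so the item can be reported as completed at the right time. Let $F\ge H$ be the first time at which some machine has finished all the jobs of its items. From time~$F$ on, run the jobs of the unstarted items consecutively on that machine.

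By Lemma~\ref{lem:sim}, the truncated cost is at most $\opt+O(\eps)=O(1)$. It remains to bound the additional waiting. Waiting inside blocks contributes at most $2\beta$, since a block has weight at most~$2\beta$ and $\sum_j\mu_j\le1$.

The weight~$U\le1$ of the unstarted items satisfies $\E[U]=O(1/H)$. After time~$F$, each of their jobs waits for an expected time of at most~$1$, which contributes $O(1/H)$. Finally, since $m\ge2$, the event $F-H>u$ requires two different items whose jobs take more than $u$ time units each in total. By independence and Markov's inequality, this has probability at most $1/(2u^2)$. Hence
\[\E[U(F-H)]\le\sqrt H\,\E[U]+\int_{\sqrt H}^\infty\frac{du}{2u^2}=O(\eps).\qedhere\]
\end{proof}

\section{The approximation scheme for general instances}\label{sec:main}

We now group the jobs by their estimates and process the groups one after another. Each group is a normalized instance after scaling.

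\begin{theorem}\label{thm:scales}
Given $\eps>0$ and estimates of rate~$1$ and value~$D$, a deterministic policy with waiting cost at most $\opt+O(\eps)D$ can be computed in time $f_2(m,\eps)\cdot\poly(|I|)$, where $f_2$ is a computable function.
\end{theorem}

\begin{proof}
Assume that $1/\eps$ is an integer, and let $N\coloneqq\eps^{-2}$. For an offset $o\in\{0,\dotsc,N-1\}$ and $g\in\mathbb Z$, define $T_g\coloneqq2^{o+gN}$ and $J_g\coloneqq\{j:T_g\le\tau_j<T_{g+1}\}$. For a fixed job~$j$, the average over all offsets of the left endpoint~$T_g$ of its group is at most $2\tau_j/N$. So we can choose an offset with
\begin{equation}\label{eq:offset}
\sum_gw(J_g)T_g\le2\eps^2D.
\end{equation}

By~\eqref{eq:estimates}, a nonempty group~$J_g$ is normalized if time is measured in units of~$T_{g+1}$ and weight in units of~$w(J_g)$. We apply Theorem~\ref{thm:core} with accuracy $\eps2^{-N}$ and obtain a policy for~$J_g$ with waiting cost at most
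\[\opt(J_g)+O(\eps2^{-N})\,w(J_g)T_{g+1}=\opt(J_g)+O(\eps)\,w(J_g)T_g.\]

We modify this policy so that it finishes in time for the next group. Follow it before time $T_{g+1}/\eps$. Afterwards, wait for the first idle machine and run all remaining jobs consecutively on it. The original policy cannot have started any of these jobs before that machine is available. The expected starting time of job~$j$ therefore increases by at most $\Pr[\bm S_j\ge T_{g+1}/\eps]\cdot T_{g+1}\le\eps\E[\bm S_j]$. The modified policy completes all jobs by time $T_{g+1}/\eps+\sum_{j\in J_g}\bm p_j$, whose expectation is at most $2T_{g+1}/\eps$.

Now run the modified policies in order of increasing~$g$, starting each one when all earlier groups have completed. This only delays jobs, so it respects the release dates. The expected delay of group~$g$ is at most $\sum_{g'<g}2T_{g'+1}/\eps\le4T_g/\eps$. By Lemma~\ref{lem:basic} and~\eqref{eq:offset}, the total waiting cost is at most
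\[(1+\eps)\bigl(\opt+O(\eps)D\bigr)+8\eps D=\opt+O(\eps)D.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $m\le n$. Hall, Schulz, Shmoys, and Wein~\cite{HSSW97} give a polynomial-time $4$-approximation algorithm for $P|r_j|\sum w_jC_j$. Applied to the mean-value instance, it yields estimates~$\tau_j$ of rate~$m$ and value $D\le4\DET$.

Choose $k\ge400$, depending only on~$\eps$, with $\sqrt{(\log k)/k}\le\eps$. If $m\le2k$, all machines form one pool. Otherwise, form pools and assign the jobs as in Theorem~\ref{thm:pools}. In both cases, the expected sum of the optimal waiting costs of the pools is at most $\opt+O(\eps)D$.

Order the jobs of each pool by their estimates. Let $\tau_j'$ be $\tau_j$ plus the total mean processing time of~$j$ and its predecessors in the pool. For every pool, these numbers are estimates of rate~$1$. By~\eqref{eq:estimates}, we have $\E[\tau_j']\le(2k+2)\tau_j$.

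Apply Theorem~\ref{thm:scales} to every pool with accuracy~$\eps/k$. The resulting policy has expected waiting cost at most
\[\opt+O(\eps)D+O(\eps/k)(2k+2)D=\opt+O(\eps)\DET.\]
As every pool has at most $2k$ machines, the running time is $f(\eps)\cdot\poly(|I|)$. During execution, the policy only rounds observed times and looks up its decisions in the tables from Lemma~\ref{lem:dp}. Dividing $\eps$ by a constant completes the proof.
\end{proof}

For fixed~$m$ we can choose $k\ge m$, and the algorithm is then deterministic. For general~$m$, every outcome of the coin tosses gives a deterministic policy of cost at least~$\OPT$. By Markov's inequality, the policy drawn in Corollary~\ref{cor:ptas} has performance ratio $1+2\eps$ with probability at least~$\frac12$.

\begin{remark}
Exact access to the distributions is not needed, so exponential distributions, for example, are covered. For the estimates we can use upper bounds on the~$\mu_j$ that are correct within a factor~$2$. In Section~\ref{sec:core}, it suffices to evaluate~\eqref{eq:gap} within~$\eps$, and to know each signature and the distribution of each~$\bar{\bm p}_j$ within $\ell_1$-distance~$\gamma/n$, keeping the weights exact. This changes the sums over a block or a round by at most~$\gamma$, and the truncated cost of any policy by at most~$H\gamma$. Both errors are absorbed by the bounds above.
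\end{remark}

\section{Open problems}

The running time of Corollary~\ref{cor:ptas} grows extremely fast with $\Delta/\eps$, and it would be valuable to find a practical policy that beats WSEPT's ratio for exponential jobs. We also do not know how to derandomize the assignment to pools, since its analysis refers to an optimal policy. Finally, Theorem~\ref{thm:main} confines the difficulty of the general problem to instances with $\OPT\ll\DET$, where high variance makes scheduling much cheaper than it is for the means. Does the quasi-polynomial approximation scheme for Bernoulli jobs~\cite{Hwa26} extend to these instances, at least for a fixed number of machines?

\end{document}
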